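\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\step}[2]{\medskip\noindent$\bullet$ \emph{Step #1: #2.}}
\numberwithin{equation}{section}

\begin{document}

\title[Boundary regularity in optimal transportation]{Sharp $\varepsilon$-regularity and partial regularity at the boundary in optimal transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a boundary $\e$-regularity theorem for general costs in which the densities, the normals to the boundaries, and the mixed second derivatives of the cost are only Dini continuous. For $C^\alpha$ data the optimal map is $C^{1,\alpha}$ up to the boundary, with no loss of exponent. We then answer a question of Chen and Figalli. On uniformly $c$-convex domains, for every nondegenerate bi-twisted $C^3$ cost, the optimal map is regular near $\HH^{n-1}$-almost every boundary point. Neither smallness nor the MTW condition is required. Without convexity this is false, even for the quadratic cost and smooth data.
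\end{abstract}

\maketitle

\section{Introduction}

Consider two bounded open sets $X,Y\subset\R^n$, $n\ge2$, carrying densities $f$ and $g$ of equal mass, and a cost $c(x,y)$. Among the maps $T$ with $T_\sharp f=g$ one looks for a minimizer of
$$\int_X c(x,T(x))f(x)\,dx .$$
We are interested in the behaviour of this minimizer near $\partial X$.

For the quadratic cost $-x\cdot y$, the global theory was developed on uniformly convex domains by Caffarelli \cite{C96} and Urbas \cite{U}. Chen, Liu, and Wang \cite{CLW} removed uniform convexity, and Collins and Tong reached the following statement.

\begin{theorem}\cite[Theorem 1.2]{CT}\label{t0}
Let $X,Y$ be bounded convex domains of class $C^{1,\alpha}$, let $0<f\in C^\alpha(\overline X)$ and $0<g\in C^\alpha(\overline Y)$, and let $c(x,y)=-x\cdot y$. Then $T\in C^{1,\alpha}(\overline X)$.
\end{theorem}

For other costs, regularity at all points is tied to the condition of Ma, Trudinger, and Wang \cite{MTW}. This condition gives smoothness on uniformly $c$-convex domains \cite{TW}, and under its strong form Hong and Wang \cite{HW} recently extended Theorem \ref{t0}. When it fails, Loeper \cite{L} showed that smooth positive densities can produce a discontinuous map. What survives is partial regularity: by an interior $\e$-regularity theorem, De Philippis and Figalli \cite{DF} proved that $T$ is regular outside a closed set of Lebesgue measure zero. For the quadratic cost and smooth data, the interior singular set has dimension at most $n-1$ \cite{CLLLW}. These partial regularity results say nothing about $\partial X$.

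The first boundary $\e$-regularity theorem is due to Chen and Figalli \cite{CF}. For $C^2$ domains, $C^\alpha$ densities, and a $C^3$ cost close to $-x\cdot y$, they showed that a map close to the identity is $C^{1,\alpha'}$ up to the boundary for some $\alpha'\le\alpha$. The following later work concerns the quadratic cost. Jhaveri \cite{J} proved H\"older continuity of $T$ on $C^{1,\alpha}$ domains, and showed that $C^1$-small perturbations of a domain can destroy continuity. Miura and Otto \cite{MO} obtained $T\in C^{1,\alpha}$ on $C^{1,\alpha}$ domains for constant densities, and Cheng, Koch, and Xiao \cite{CKX} extended this to $C^\alpha$ densities. Chen and Figalli also raised the question of whether the hypotheses of $\e$-regularity hold at $\HH^{n-1}$-almost every boundary point. It is recorded as open in \cite{MO}.

This paper has two goals. The first is a sharp $\e$-regularity theorem for general costs (Theorem \ref{t1}). It requires only Dini continuity of $f$, $g$, $D_{xy}c$, and the normals, and the condition on the normals cannot be weakened. In particular, in \cite[Theorem 2.2]{CF} one can take $\alpha'=\alpha$, with $C^{1,\alpha}$ domains and a $C^{2,\alpha}$ cost.

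The second goal is to answer the almost everywhere question. For general smooth domains the answer is no, even if $T$ is a homeomorphism between the closures (Theorem \ref{t3}). For uniformly $c$-convex domains the answer is yes, for every cost satisfying the standing assumptions of \cite{CF} up to the boundary (Theorem \ref{t2}). So, on the class of domains considered in \cite{TW}, dropping the MTW condition can destroy boundary regularity only on a closed $\HH^{n-1}$-null set.

Let us describe the proofs. As in the variational approach of Goldman and Otto \cite{GO} and its extensions \cite{MO,OPR}, Theorem \ref{t1} comes from harmonic approximation and a Campanato iteration. Two observations make the argument short. The modulus of continuity of $D_{xy}c$ is stable under the changes of variables that flatten the boundaries, so for general costs we may assume that both boundaries are flat. Also, Kantorovich duality directly yields a Caccioppoli inequality, so no competitor has to be constructed.

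For Theorem \ref{t2}, Alexandrov's theorem on $\partial X$ only bounds the tangential Hessian of the potential from above. The Hessian may degenerate, and this is what happens in the counterexamples. We first prove obliqueness almost everywhere, by testing cyclical monotonicity on three boundary points. We then normalize the sections in the manner of Caffarelli \cite{C96}. They need not be convex, but the curvature of $\partial X$ makes the non-quadratic part of the cost negligible on them. Finally we blow up along scales that maximize a weighted volume ratio, and apply to the limit the monotonicity formula of Collins and Tong \cite{CT}, which has a precursor in \cite{Yu}. We include a short proof of that formula which needs no regularity of the potential.

In Section 2 we fix the notation and state the results. Section 3 derives the corollaries. Theorems \ref{t1}, \ref{t2}, and \ref{t3} are proved in Sections 4, 5, and 6.

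\section{Preliminaries and main results}

We write $x=(x',x_n)$ and $H:=\{x_n>0\}$, and denote by $B_r$ and $B_r'$ the balls centered at the origin in $\R^n$ and $\R^{n-1}$. The densities are always bounded away from zero and infinity on $X$ and $Y$, and $\alpha\in(0,1)$. The cost is at least $C^1$ on $\overline X\times\overline Y$, and we set $b:=-c$.

Let $\gamma$ be an optimal plan and let $\Gamma$ be its support, a compact set which projects onto $\overline X$ and onto $\overline Y$. By Kantorovich duality \cite[Theorem 5.10]{V} there are continuous potentials
$$u(x)=\max_{y\in\overline Y}\{b(x,y)-v(y)\},\qquad v(y)=\max_{x\in\overline X}\{b(x,y)-u(x)\}$$
such that $\Gamma\subset G:=\{(x,y):u(x)+v(y)=b(x,y)\}$. If $(x,y)\in G$ we call $x$ and $y$ \emph{partners}. In this case
\begin{equation}\label{supp}
u(z)-u(x)\ge b(z,y)-b(x,y)\qquad\forall\,z\in\overline X .
\end{equation}

A pair $(x_0,y_0)\in\Gamma$ is \emph{regular} if there are relatively open neighbourhoods $\mathcal U\subset\overline X$ of $x_0$ and $\mathcal V\subset\overline Y$ of $y_0$ such that $\{(x,y)\in\Gamma: x\in\mathcal U\text{ or }y\in\mathcal V\}$ is the graph of a $C^1$ diffeomorphism $T:\mathcal U\to\mathcal V$. Then $\nabla u=D_xb(x,T(x))$ in $\mathcal U$, so $u\in C^{2,\alpha}$ there if $T\in C^{1,\alpha}$ and $c\in C^{2,\alpha}$.

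This structure is preserved if we multiply $\gamma$ or $b$ by a positive constant, add to $b$ a function of one variable, or change coordinates by $C^1$ diffeomorphisms $x=\Phi(\tilde x)$, $y=\Psi(\tilde y)$. In the last case $D_{xy}b=(b_{x_iy_j})$ is replaced by
\begin{equation}\label{cov}
D\Phi^{T}\,D_{xy}b\,D\Psi .
\end{equation}

A \emph{modulus} is a concave nondecreasing function $\omega$, positive on $(0,\infty)$, with $\omega(0^+)=0$. We set $[\omega]:=\int_0^1\omega(s)\,ds/s$, so that $\omega(1)\le[\omega]$. In the local theorem, $P,Q\in C^1(\R^{n-1})$ vanish at the origin together with their gradients, and we assume
\begin{gather}
X\cap B_1=\{x_n>P(x')\}\cap B_1,\qquad Y\cap B_1=\{y_n>Q(y')\}\cap B_1,\label{h1}\\
|f-1|+|g-1|+|D_{xy}b-\Id|\le\e\quad\text{in }(X\cap B_1)\times(Y\cap B_1),\label{h2}\\
\int_{B_1\times\R^n}|x-y|^2d\gamma\le\e^2,\qquad |x-y|\le\tfrac1{20}\ \text{ on }\Gamma\cap\{\min(|x|,|y|)<1\},\label{h3}\\
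\nabla P,\ \nabla Q,\ f,\ g,\ D_{xy}b\ \text{ have modulus of continuity $\omega$ in the unit balls.}\label{h4}
\end{gather}

\begin{theorem}\label{t1}
For every $\beta\in(0,1)$ there are $\e_0,C>0$, depending only on $n$ and $\beta$, with the following property. If \eqref{h1}--\eqref{h4} hold and $\e+[\omega]\le\e_0$, then every $(x,y)\in\Gamma$ with $x\in B_{1/50}$ is regular. Moreover, for $x,z\in\overline X\cap B_{1/50}$ and $r=|x-z|$, we have $|DT(x)-\Id|\le C(\e+[\omega])$ and
\begin{equation}\label{est}
|DT(x)-DT(z)|\le C\left(\e r^\beta+\int_0^r\frac{\omega(s)}s\,ds+r^\beta\int_r^1\frac{\omega(s)}{s^{1+\beta}}\,ds\right).
\end{equation}
The same holds if \eqref{h1} is replaced by $B_1\subset X\cap Y$.
\end{theorem}

For $\omega(s)=\delta s^\alpha$ and $\beta>\alpha$ this gives $\|DT-\Id\|_{C^\alpha}\le C(n,\alpha)(\e+\delta)$.

For the global theorem we use the usual conditions on the cost, imposed up to the boundary.

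\smallskip
(\textbf{C0}) $c$ is of class $C^3$ in a neighbourhood of $\overline X\times\overline Y$.

(\textbf{C1}) $D_xc(x,\cdot)$ is injective on $\overline Y$ for each $x\in\overline X$.

(\textbf{C2}) $D_yc(\cdot,y)$ is injective on $\overline X$ for each $y\in\overline Y$.

(\textbf{C3}) $D_{xy}c$ is invertible on $\overline X\times\overline Y$.
\smallskip

\noindent Two $C^2$ domains are \emph{uniformly $c$-convex} if, for all $(x,y)\in\overline X\times\overline Y$, the domains $D_yc(X,y)$ and $D_xc(x,Y)$ are convex with strictly positive principal curvatures.

\begin{theorem}\label{t2}
Let $c$ satisfy {\rm(\textbf{C0})--(\textbf{C3})}, let $X,Y$ be uniformly $c$-convex domains of class $C^2$, and let $0<f\in C^\alpha(\overline X)$, $0<g\in C^\alpha(\overline Y)$. Then there are closed sets $\Sigma_X\subset\overline X$ and $\Sigma_Y\subset\overline Y$ with
$$|\Sigma_X|=|\Sigma_Y|=0,\qquad \HH^{n-1}(\Sigma_X\cap\partial X)=\HH^{n-1}(\Sigma_Y\cap\partial Y)=0,$$
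such that $T:\overline X\setminus\Sigma_X\to\overline Y\setminus\Sigma_Y$ is a diffeomorphism, locally of class $C^{1,\alpha}$ up to the boundary. In particular $u\in C^{2,\alpha}_{\rm loc}(\overline X\setminus\Sigma_X)$.
\end{theorem}

Neither convexity in Theorem \ref{t2} nor the Dini condition in Theorem \ref{t1} can be omitted.

\begin{theorem}\label{t3}
Let $c(x,y)=-x\cdot y$ and $f=g=1$.
\begin{itemize}
\item[(i)] For every $n\ge2$ there are a smooth domain $X$ and a ball $Y$ such that, on a set of positive $\HH^{n-1}$-measure in $\partial X$, no point has a neighbourhood in which $T$ is Lipschitz.
\item[(ii)] For $n=2$ the same can happen with $X$ smooth and simply connected, $Y$ smooth and convex, and $T:\overline X\to\overline Y$ a homeomorphism.
\item[(iii)] Let $n=2$, $\e>0$, and let $\omega$ be a modulus with $[\omega]=\infty$. Then there are $X,Y$ satisfying \eqref{h1}--\eqref{h4} with modulus $\e\omega$ such that $T$ is not Lipschitz in any neighbourhood of the origin.
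\end{itemize}
\end{theorem}

The next two consequences of Theorem \ref{t1} sharpen Theorem 2.2 and Corollary 2.4 of \cite{CF}.

\begin{corollary}\label{c1}
Let $\{x_n>P\}\cap B_{1/2}\subset X\subset\{x_n>P\}\cap B_2$, and likewise for $Y$ and $Q$. Suppose that the $C^{1,\alpha}$ norms of $P,Q$, the $C^\alpha$ norms of $f,g$ in $B_{1/2}$, and the $C^{2,\alpha}$ norm of $c$ are at most $K$. There are $\delta,\rho>0$, depending only on $n,\alpha,K$, such that
$$\|P\|_\infty+\|Q\|_\infty+\|f-1\|_\infty+\|g-1\|_\infty+\|c+x\cdot y\|_{C^2}+\bigl\|u-\tfrac12|x|^2\bigr\|_\infty\le\delta$$
implies $u\in C^{2,\alpha}(\overline X\cap B_\rho)$.
\end{corollary}

\begin{corollary}\label{c2}
Let $X,Y,f,g$ be as in Theorem \ref{t0}. For every $K$ there is $\delta>0$ such that, if $\|c\|_{C^{2,\alpha}}\le K$ and $\|c+x\cdot y\|_{C^2}\le\delta$, then $T:\overline X\to\overline Y$ is a $C^{1,\alpha}$ diffeomorphism and $u\in C^{2,\alpha}(\overline X)$.
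\end{corollary}

\begin{remark}
We do not know whether Theorem \ref{t2} holds for domains that are $c$-convex but not uniformly so. Our proof also gives no bound below $n-1$ for the dimension of $\Sigma_X\cap\partial X$.
\end{remark}

\section{Proof of the corollaries}

\noindent\emph{Proof of Corollary \ref{c1}.}
If $(x,y)\in\Gamma$, then \eqref{supp} gives $|x-y|^2\le|z-y|^2+8\delta$ for all $z\in\overline X$. Take $z=y+2\delta e_n$ if $|y|\le1/4$, and $z=x+(y-x)/20+2\delta e_n$ if $|x|\le1/4$. Since $x_n,y_n\ge-\delta$, in both cases $z\in\overline X$, and we obtain $|x-y|\le C\sqrt\delta$. After dilating $B_r$ to $B_1$, conditions \eqref{h1}--\eqref{h4} hold with $\omega(s)=CKr^\alpha s^\alpha$ and $\e=C\sqrt\delta/r$, provided $\sqrt\delta\ll r$. Choose first $r$ and then $\delta$ small, and apply Theorem \ref{t1}.\qed

\medskip
\noindent\emph{Proof of Corollary \ref{c2}.}
It suffices to prove the conclusion, for large $k$, along any sequence of costs $c_k\to-x\cdot y$ in $C^2$ that is bounded in $C^{2,\alpha}$. Let $T_0$ be the optimal map for $-x\cdot y$. By Theorem \ref{t0}, applied in both directions, $T_0$ is a $C^{1,\alpha}$ diffeomorphism of the closures, with symmetric positive definite differential.

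By stability \cite[Theorem 5.20]{V}, each point of the graph of $T_0$ is a limit of points of $\Gamma_k$. Hence, by \eqref{supp}, any limit point $(x,y)$ of $\Gamma_k$ satisfies $(x-z)\cdot(y-T_0(z))\ge0$ for all $z\in\overline X$. Choosing $T_0(z)=(y+T_0(x))/2$ and using the strict monotonicity of $T_0$, we get $z=x$, so $y=T_0(x)$. Thus $\Gamma_k$ converges uniformly to the graph of $T_0$.

Given $x_0\in\overline X$, put $W=DT_0(x_0)$ and substitute $x=x_0+rW^{-1/2}\tilde x$, $y=T_0(x_0)+rW^{1/2}\tilde y$. Now $T_0$ has differential $\Id$ at the origin, the two densities agree there, and so do the inner normals if $x_0\in\partial X$. After a rotation and a normalization of $\gamma$ and $b$, Theorem \ref{t1} applies for $r$ small and fixed and $k$ large. By compactness of $\overline X$, for large $k$ all pairs of $\Gamma_k$ are regular and the map is $C^{1,\alpha}$.\qed

\section{Proof of the $\e$-regularity theorem}

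Let $D$ be either $H$ or $\R^n$. We call the transport problem \emph{$(\e,\delta)$-flat on $D$} if
\begin{itemize}
\item[(F1)] $X\cap B_2=Y\cap B_2=D\cap B_2$, and $|f-1|$, $|g-1|$, $|D_{xy}b-\Id|$ are at most $\delta$ there;
\item[(F2)] $|x-y|\le1$ whenever $(x,y)\in\Gamma$ and $\min(|x|,|y|)<1$;
\item[(F3)] $\int_{B_1\times\R^n}|x-y|^2d\gamma\le\e^2$.
\end{itemize}
We shall use the following fact twice. If $x,y\in\overline D$ and $\min(|x|,|y|)<R$, then
\begin{equation}\label{diag}
(x-z)\cdot(y-z)\ge0\quad\forall\,z\in\overline D\cap B_R\qquad\Longrightarrow\qquad x=y .
\end{equation}
Indeed, if $x\ne y$ the product is negative on the open segment joining them.

\begin{lemma}\label{harm}
There is $C_0=C_0(n)$ such that for every $\tau>0$ there is $\e_1>0$ with the following property. If the problem is $(\e,\e_1\e)$-flat on $D$ with $0<\e\le\e_1$, then:
\begin{itemize}
\item[(a)] $|x-y|\le\tau$ whenever $(x,y)\in\Gamma$ and $\min(|x|,|y|)\le3/4$;
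\item[(b)] there is a harmonic function $h$, even in $x_n$ if $D=H$, with $\|h\|_{C^3(B_{1/2})}\le C_0$ and
$$\int_{B_{1/4}\times\R^n}|y-x-\e\nabla h(x)|^2d\gamma\le\tau^2\e^2 .$$
\end{itemize}
\end{lemma}

\begin{proof}
Take a sequence of $(\e,\delta)$-flat problems with $\e\to0$ and $\delta/\e\to0$. It suffices to prove (a) and (b) for the late terms of a subsequence. We omit the index. Subtracting $b(\cdot,0)$ from $b$ and from $u$, we have $|D_xb(z,y)-y|\le2\delta$ for $z,y\in\overline D\cap B_2$. So \eqref{supp} gives
\begin{equation}\label{star}
u(z)\ge u(x)+y\cdot(z-x)-2\delta|z-x|
\end{equation}
for $(x,y)\in\Gamma\cap(B_2\times B_2)$ and $z\in\overline D\cap B_2$. In particular, any two such pairs satisfy $(x-\bar x)\cdot(y-\bar y)\ge-4\delta|x-\bar x|$. By (F3), every $(z,z)$ with $z\in\overline D\cap B_1$ is a limit of points of $\Gamma$. Thus (a) follows from (F2) and \eqref{diag}.

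By \eqref{star}, $u$ is Lipschitz in $D\cap B_1$ and $|\nabla u(x)-y|\le2\delta$ for $\gamma$-a.e.\ $(x,y)$ with $x\in B_1$. Hence $\varphi:=(u-\frac12|x|^2)/\e$, normalized to have mean zero, is bounded in $W^{1,2}(D\cap B_1)$ by a dimensional constant. It converges to some $h$ weakly in $W^{1,2}$ and strongly in $L^2$. For $\zeta\in C_c^\infty(B_{3/4})$, by (a) and Taylor's formula,
$$O(\delta)=\int\bigl(\zeta(y)-\zeta(x)\bigr)d\gamma=\e\int_D\nabla\zeta\cdot\nabla\varphi\,f\,dx+O(\delta+\e^2).$$
So $\int_D\nabla\zeta\cdot\nabla h=0$. After even reflection if $D=H$, the function $h$ is harmonic in $B_{3/4}$, and $\|h\|_{C^3(B_{1/2})}\le C_0$.

Set $\Pi:=\frac12|x|^2+\e h$ and $w:=\varphi-h$, so that $u=\Pi+\e w$ up to a constant and $\|w\|_{L^2}\to0$. For small $\e$, the map $\nabla\Pi$ is a diffeomorphism of $B_{2/3}$ onto a set containing $B_{3/5}$. It preserves the sign of $x_n$ if $D=H$, and $\det D^2\Pi=1+O(\e^2)$. Restrict $\gamma$ to $\{|y|<3/5\}$ and define $z$ by $\nabla\Pi(z)=y$. By (a), the laws of $x$ and $z$ have bounded densities in $D\cap B_{2/3}$, and both densities equal $1+O(\delta+\e^2)$ in $D\cap B_{1/2}$. By \eqref{star},
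$$\e\bigl(w(z)-w(x)\bigr)\ge\Pi(x)-\Pi(z)-\nabla\Pi(z)\cdot(x-z)-2\delta|x-z|\ge\tfrac18|x-z|^2-8\delta^2 .$$
Take $\chi\in C_c^\infty(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/4}$. Multiply the inequality by $\chi(x)^2+\chi(z)^2$, and note that
\begin{multline*}
\bigl(\chi(x)^2+\chi(z)^2\bigr)\bigl(w(z)-w(x)\bigr)\\
=2\bigl[(\chi^2w)(z)-(\chi^2w)(x)\bigr]-\bigl(\chi(z)^2-\chi(x)^2\bigr)\bigl(w(x)+w(z)\bigr).
\end{multline*}
For $I:=\int(\chi(x)^2+\chi(z)^2)|x-z|^2d\gamma$, integration and the Cauchy--Schwarz inequality give
$$I\le C\e(\delta+\e^2)\|w\|_{L^2}+C\e I^{1/2}\|w\|_{L^2}+C\delta^2 .$$
Therefore $I=o(\e^2)$. Since $|y-\nabla\Pi(x)|\le2|z-x|$, this proves (b).
\end{proof}

We now iterate the lemma. Only the modulus of the data at one pair is needed, a fact that will matter in Section 5. Set
$$\sigma(r):=r^\beta\left(\e+\int_r^1\frac{\omega(s)}{s^{1+\beta}}\,ds\right).$$

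\begin{proposition}\label{iter}
There are $\theta\in(0,1/8)$ and $\e_2,C>0$, depending only on $n$ and $\beta$, such that the following holds. Let the problem be $(\e,\e)$-flat on $D$, let $(0,\bar y)\in\Gamma$, and suppose that for $x,y\in D\cap B_2$
$$|f(x)-f(0)|+|g(y)-g(\bar y)|+|D_{xy}b(x,y)-D_{xy}b(0,\bar y)|\le\omega(|x|+|y-\bar y|).$$
Assume $\e+[\omega]\le\e_2$ and put $r_k:=\theta^k$. Then for each $k\ge0$ there are coordinates
$$x=r_kL_k\tilde x,\qquad y=p_k+r_kM_k\tilde y,$$
with $L_kD=M_kD=p_k+D=D$ and $|L_k-\Id|+|M_k-\Id|\le C(\e+[\omega])$, in which the problem is $(C\sigma(r_k),C\sigma(r_k))$-flat on $D$. Here $b$ is divided by $r_k^2$, and $\gamma$ by a constant comparable to $r_k^n$.
\end{proposition}

\begin{proof}
We construct the coordinates by induction, so that the $k$-th problem is $(\eta_k,\delta_k)$-flat, starting from the given coordinates and $\eta_0=\delta_0=\e$. The parameters $\theta$, $\tau$, $\e_2$ will be chosen small, in this order, and $\e_1=\e_1(\tau)$.

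Work in the $k$-th coordinates and apply Lemma \ref{harm} with $\eta:=\eta_k+\delta_k/\e_1$ in place of $\e$. Put $p:=\eta\nabla h(0)$ and $R:=(\Id+\eta D^2h(0))^{1/2}$. Since $h$ is harmonic, $\det R=1+O(\eta^2)$. If $D=H$, then $p_n=0$ and $R$ is block diagonal. We substitute
$$x=\theta R^{-1}J_1\hat x,\qquad y=p+\theta RJ_2\hat y,$$
where $J_1,J_2$ are chosen as follows. By (F2), the base pair $(0,\bar y)$ lies in the region where (F1) holds. So, for $J_1=J_2=\Id$, the ratio of the new densities at the base pair is $1+O(\delta_k+\eta^2)$, and the mixed derivative of $\theta^{-2}b$ there is $\Id+O(\delta_k)$. Factor the latter as $\Lambda U$, with $\Lambda$ lower and $U$ upper triangular, both equal to $\Id+O(\delta_k)$. Take $J_1=\lambda\Lambda^{-T}$ and $J_2=\lambda^{-1}U^{-1}$. These matrices are upper triangular with positive diagonal, so they preserve $D$. With a suitable $\lambda=1+O(\delta_k+\eta^2)$ and a normalization of $\gamma$, at the base pair the mixed derivative is now exactly $\Id$ and both densities equal $1$.

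If $(x,y)\in\Gamma$ and $\min(|\hat x|,|\hat y|)<1$, then $\min(|x|,|y|)\le3/4$. By Lemma \ref{harm}(a), $|\hat x-\hat y|\le C(\tau+\eta)/\theta\le1$, which is (F2). For these pairs
$$|\hat y-\hat x|\le C\theta^{-1}|y-p-R^2x|+C(\delta_k+\eta^2).$$
If $|\hat x|<1$, then $|x|\le2\theta$ and $|x+\eta\nabla h(x)-p-R^2x|\le C\eta\theta^2$. Thus, by Lemma \ref{harm}(b),
$$\left(\int_{|\hat x|<1}|\hat x-\hat y|^2d\hat\gamma\right)^{1/2}\le C\bigl(\theta+\tau\theta^{-1-n/2}+\eta\bigr)\eta+C\delta_k\le\theta^\beta\eta+C\delta_k .$$
So (F3) holds with $\eta_{k+1}:=\theta^\beta\eta_k+C\delta_k$, where $C$ now depends on $n$ and $\beta$.

The base pair has $\hat x=0$, hence $|\hat y|\le1$. As long as $L_{k+1},M_{k+1}$ are within $1/2$ of $\Id$, the new balls $B_2$ therefore lie within distance $Cr_{k+1}$ of the base pair in the original coordinates. This gives (F1) with $\delta_{k+1}:=C\omega(r_{k+1})$.

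The recursion yields $\eta_k+\delta_k\le C\sigma(r_k)$, and $\sum_k\sigma(r_k)\le C(\e+[\omega])$. Also $|L_{k+1}-L_k|+|M_{k+1}-M_k|\le C(\eta_k+\delta_k)$. Hence all the smallness conditions used above persist if $\e_2$ is small.
\end{proof}

\noindent\emph{Proof of Theorem \ref{t1}.}

\step{1}{Flattening}
Use $(x',x_n-P(x'))$ and $(y',y_n-Q(y'))$ as coordinates. These maps preserve volume. By \eqref{cov}, the hypotheses hold in $B_{1/2}$ with $P=Q=0$, after replacing $\e$ by $C(\e+\omega(1))$, $\omega$ by $C\omega$, and $1/20$ by $1/10$. The right-hand side of \eqref{est} changes at most by a constant factor, and it controls $\omega(r)$. So it suffices to prove the theorem in the new coordinates, on $B_{1/45}$. Since now $\e\ge\omega(1)$, the values of $\sigma$ at comparable radii are comparable.

We claim that for every $x_0\in\overline H\cap B_{1/40}$ the fibre of $\Gamma$ over $x_0$ is a single point, and that for every $r\le1/10$ there is an affine map $\ell=\ell_{x_0,r}$ with
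\begin{equation}\label{camp}
|D\ell-\Id|\le C(\e+[\omega]),\qquad r^{-n}\int_{B_r(x_0)\times\R^n}|y-\ell(x)|^2d\gamma\le Cr^2\sigma(r)^2 .
\end{equation}
For $r$ bounded below one can take $\ell(x)=x$.

\step{2}{Boundary points}
Let $x_0\in\partial H$. Translating both variables by $x_0$ and dilating by $10$ gives a $(C\e,C\e)$-flat problem on $H$, to which we apply Proposition \ref{iter}. Then \eqref{camp} is (F3) in the coordinates of the appropriate scale, $\ell$ being the map $\tilde y=\tilde x$. By (F2), the fibre over $x_0$ lies within $Cr_k$ of the $k$-th centre $p_k\in\partial H$ for all $k$. So it is a single point of $\partial H$.

\step{3}{Interior points}
Let $x_0$ have height $d>0$. Consider the coordinates of Step 2 at the point $(x_0',0)$, with $k$ the largest index such that $d\le r_k/40$. In these coordinates $x_0$ becomes a point $\tilde x_0\in B_{1/2}$ of height at least $\theta/8$. If $\e_0$ is small, Lemma \ref{harm}(a) gives $|\tilde x-\tilde y|\le\theta/20$ for the pairs with $\min(|\tilde x|,|\tilde y|)\le3/4$.

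Translate both variables by $\tilde x_0$ and dilate by $20/\theta$. The resulting problem is $(C\sigma(d),C\sigma(d))$-flat on $\R^n$, and its data have modulus $C\omega(d\,\cdot)$. Since
$$\Bigl(\frac rd\Bigr)^\beta\left(\sigma(d)+\int_{r/d}^1\frac{\omega(ds)}{s^{1+\beta}}\,ds\right)=\sigma(r),$$
Proposition \ref{iter} with $D=\R^n$ gives \eqref{camp} for $r\le d/C$, and shows that the fibre is a single point. For $r\ge d/C$ we use Step 2 on the ball $B_{r+d}((x_0',0))$. The claim is proved.

\step{4}{Conclusion}
Over $\overline H\cap B_{1/40}$ the compact set $\Gamma$ is the graph of a map $T$, which is therefore continuous. We argue as in Campanato's theorem. By \eqref{camp}, if $|x-z|\le r$ and $r/2\le r'\le r$, then $\ell_{x,r}$ and $\ell_{z,r'}$ differ by at most $Cr\sigma(r)$ on $B_r(x)$, and their gradients by at most $C\sigma(r)$. (Compare both with $\ell_{x,2r}$.) Summing over dyadic radii, we find that $T$ is differentiable, $DT(x)=\lim_{r\to0}D\ell_{x,r}$, and
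$$|DT-\Id|\le C(\e+[\omega]),\qquad |DT(x)-DT(z)|\le C\int_0^{|x-z|}\frac{\sigma(s)}s\,ds .$$
By Fubini's theorem this is \eqref{est}.

As $DT$ is close to $\Id$ and $T$ sends $\partial H$ into $\partial H$, the map $T$ is a diffeomorphism onto a relatively open subset of $\overline H$. By Lemma \ref{harm}(a), a pair of $\Gamma$ with $y\in T(\overline H\cap B_{1/45})$ has $x\in B_{1/40}$, so it lies on the graph. Hence the pairs over $B_{1/45}$ are regular.

If $B_1\subset X\cap Y$, we apply Proposition \ref{iter} with $D=\R^n$ directly at every point and conclude in the same way.\qed

\begin{lemma}\label{point}
Assume \eqref{h1}--\eqref{h3} and $(0,0)\in\Gamma$. Suppose that $\nabla P$, $\nabla Q$, $f$, $g$, $D_{xy}b$ are of class $C^\alpha$, with arbitrary norms, and that they have modulus $\omega$ at the origin. If $\e+[\omega]$ is smaller than a dimensional constant, then $(0,0)$ is regular and $T$ is $C^{1,\alpha}$ near the origin.
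\end{lemma}

\begin{proof}
Flatten as in Step 1 and apply Proposition \ref{iter} at $(0,0)$, with $\beta=1/2$. The matrices $L_k,M_k$ stay close to $\Id$, so in the $k$-th coordinates the $C^\alpha$ seminorms of the data tend to zero. Also $\sigma(r_k)\to0$. By Lemma \ref{harm}(a), after dilating $B_{1/2}$ to $B_1$, Theorem \ref{t1} applies for large $k$ with any fixed $\beta>\alpha$.
\end{proof}

\section{Almost everywhere regularity}

\noindent\emph{Proof of Theorem \ref{t2}.}
By \cite[Theorem 1.3]{DF}, under our assumptions $T$ is a $C^{1,\alpha}_{\rm loc}$ diffeomorphism between open subsets of full measure of $X$ and $Y$. The corresponding pairs are regular. We shall prove that $\HH^{n-1}$-a.e.\ $x_0\in\partial X$ belongs to a regular pair near which $T$ is $C^{1,\alpha}$. By symmetry the same holds on $\partial Y$. The theorem follows by letting $\Sigma_X$ and $\Sigma_Y$ be the complements of the projections of the set of all regular pairs near which $T$ is $C^{1,\alpha}$.

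Below, $\kappa$ and $C$ denote positive constants that may depend on the pair under study.

\step{1}{Normal coordinates}
Let $(x_0,y_0)\in G$ with $x_0\in\partial X$. Replace $b$ by
$$b(x,y)-b(x,y_0)-b(x_0,y)+b(x_0,y_0),$$
and modify the potentials accordingly, so that $u,v\ge0$ and $u(x_0)=v(y_0)=0$. With $M=D_{xy}b(x_0,y_0)$, take $M^{-T}D_yb(x,y_0)$ and $D_xb(x_0,y)$ as new coordinates. These changes are of class $C^2$, so the densities remain $C^\alpha$ and $D_{xy}b$ remains $C^1$. Now $x_0=y_0=0$, both domains are uniformly convex, and
$$b(x,y)=x\cdot y+E(x,y),$$
where $E$ and $D_{xy}E$ vanish on $\{x=0\}\cup\{y=0\}$. Hence $D_xD_{xy}E=0$ on $\{y=0\}$ and $D_yD_{xy}E=0$ on $\{x=0\}$. Integrating along segments, we find a bounded nondecreasing function $\varpi$ with $\varpi(0^+)=0$ such that, on $\overline X\times\overline Y$,
\begin{equation}\label{E}
|D_{xy}E|\le|x|\varpi(|y|),\qquad |E|\le|x|^2|y|\varpi(|y|),\qquad |E|\le|x||y|^2\varpi(|x|).
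\end{equation}
These properties survive any fixed substitution $x=A\tilde x$, $y=A^{-T}\tilde y$. So we may assume that $X=\{x_n>P(x')\}$ near the origin, with $P(0)=0$, $\nabla P(0)=0$, $D^2P(0)>0$, and that
$$x_n\ge\kappa|x|^2\quad\text{on }\overline X .$$

For $(x,y)\in\partial X\times\partial Y$ with inner normals $\nu,\nu^*$, set
$$\Theta(x,y):=\nu^*(y)\cdot\bigl(D_{xy}b(x,y)\bigr)^{-1}\nu(x).$$
By \eqref{cov}, the sign of $\Theta$ does not depend on the coordinates. In normal coordinates $\Theta(0,y)=\nu^*(y)\cdot e_n$.

\step{2}{Boundary points have boundary partners}
The following lemma is close to a result proved under the MTW condition in \cite{FKM}.

\begin{lemma}\label{bdry}
If $(x_0,y_0)\in G$ and $x_0\in\partial X$, then $y_0\in\partial Y$ and $\Theta(x_0,y_0)\ge0$.
\end{lemma}

\begin{proof}
Otherwise, in normal coordinates, $-te_n\in Y$ for all small $t>0$. Fix such a $t$. For small $r$, the tube $\{|y'|<r,\ t/2<-y_n<t\}$ lies in $Y$. If $y$ is in the tube and $x$ is a partner of $y$, then by \eqref{E}
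$$0\le b(x,y)\le r|x|-\tfrac t2x_n+2t\varpi(2t)|x|^2\le r|x|-\tfrac t4x_n,$$
provided $t$ is small. So $|x|\le Cr$ and $x_n\le Cr^2$. Mass balance gives $r^{n-1}\le Cr^{n+1}$, which is false for small $r$.
\end{proof}

The restriction of $u$ to $\partial X$ is semiconvex in $C^2$ charts. Call $x_0\in\partial X$ \emph{good} if this restriction has a second order Taylor expansion at $x_0$. By Alexandrov's theorem \cite[Theorem 14.25]{V}, almost every point is good, and the subdifferential is differentiable at good points. In normal coordinates at a good point, $\hat u(x'):=u(x',P(x'))\ge0$ therefore satisfies
\begin{equation}\label{alex}
\hat u(x')\le C|x'|^2,\qquad p=Nx'+o(|x'|)\quad\text{for all subgradients $p$ of $\hat u$ at $x'$},
\end{equation}
with $N$ a symmetric matrix.

A good point has only one partner. Indeed, let $y\neq0$ be another partner of the origin. Since $D_xb(0,y)=y$ and $\nabla\hat u(0)=0$, \eqref{supp} gives $y=se_n$. By Lemma \ref{bdry}, $0$ and $y$ lie on $\partial Y$, with $\nu^*(0)\cdot e_n\ge0$ and $\nu^*(y)\cdot e_n\ge0$. Strict convexity gives $y\cdot\nu^*(0)>0>y\cdot\nu^*(y)$, so $s$ is both positive and negative, a contradiction.

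We denote the unique partner of a good point $x_0$ by $T(x_0)$. Note that $(x_0,T(x_0))\in\Gamma$. Since $G$ is compact, the partners of $x$ tend to $T(x_0)$ as $x\to x_0$.

\step{3}{Obliqueness}

\begin{lemma}\label{obl}
We have $\Theta(x,T(x))>0$ at almost every good point.
\end{lemma}

\begin{proof}
The set $\mathcal N$ of good points where $\Theta(x,T(x))=0$ is measurable. Suppose it has a density point $x_0\in\mathcal N$, and use normal coordinates there. Write $x=(x_1,x'',x_n)$, where $x''$ is absent if $n=2$. After a rotation $\nu^*(0)=e_1$, so $Y=\{y_1>Q(y'',y_n)\}$ near the origin, with $Q(0)=0$ and $\nabla Q(0)=0$. Put $k:=P_{11}(0)>0$ and $k^*:=Q_{nn}(0)>0$.

Let $x\in\partial X$ tend to $0$, and let $y$ be a partner of $x$. By \eqref{supp}, the gradient of $z'\mapsto b((z',P(z')),y)$ at $x'$ is a subgradient of $\hat u$. By \eqref{E} it equals $y'+O(|x||y|)$. Thus \eqref{alex} gives $y'=Nx'+o(|x'|)$. Since always $y_1\ge0$, we get $(Nx')_1\ge0$ for all $x'$, that is, $Ne_1=0$.

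Fix $\e>0$ and let $r$ be small depending on $\e$. Consider $x\in\mathcal N$ with $x_1=t\in[r,6r]$ and $|x''|\le\e r$, and let $y=T(x)$. Then $y''=O(\e r)$. Since $D_{xy}b(x,y)=\Id+o(r)$, the equation $\Theta(x,y)=0$ reads
$$P_1(x')+Q_n(y'',y_n)=o(r).$$
It follows that
$$x_n=\frac{kt^2}2+O(\e r^2),\qquad y_n=-\frac{kt}{k^*}+O(\e r),\qquad y_1=\frac{k^2t^2}{2k^*}+O(\e r^2).$$
By density and Fubini's theorem, there are three such points $x^1,x^2,x^3$ with the same $x''$ and with $t_i\in[(2i-1)r,2ir]$. Let $y^i=T(x^i)$. As $E(x^i,y^j)=o(r^3)$,
$$b(x^i,y^j)=\frac{k^2}{2k^*}\,t_it_j(t_j-t_i)+x''\cdot(y^j)''+O(\e r^3).$$
With $y^4:=y^1$, cyclical monotonicity gives
$$0\ge\sum_{i=1}^3\bigl[b(x^i,y^{i+1})-b(x^i,y^i)\bigr]=\frac{k^2}{2k^*}(t_2-t_1)(t_3-t_2)(t_3-t_1)+O(\e r^3).$$
The product of the three differences is at least $3r^3$, so this is false for small $\e$.
\end{proof}

From now on we fix a good point with $\Theta>0$, and we prove that it belongs to a regular pair.

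\step{4}{Approximate convexity}
In normal coordinates $\nu\cdot\nu^*>0$ at the origin. Choose $A$ mapping $e_n$ to $\nu^*$ and $e_n^\perp$ onto $\nu^\perp$. After the substitution $x=A\tilde x$, $y=A^{-T}\tilde y$, both inner normals equal $e_n$. Thus $y_n\ge0$ on $\overline Y$, and $Y=\{y_n>Q(y')\}$ near the origin, with $Q(0)=0$ and $\nabla Q(0)=0$. Testing the definition of $v$ with $x=(sy',P(sy'))$, for a small fixed $s$, and using \eqref{E} and \eqref{alex}, we get
\begin{equation}\label{vlow}
v(y)\ge s|y'|^2-Cs^2|y'|^2\ge\kappa|y'|^2\qquad\text{on }\overline Y .
\end{equation}

By Step 2, $v>0$ away from the origin. We claim that the same is true of $u$. Suppose $u(\bar x)=0$ with $\bar x\ne0$, so that $\bar x_n>0$ and $v(y)\ge b(\bar x,y)\ge\bar x\cdot y-C|y|^2$. Let $(x,y)\in G$ with $x$, and hence $y$, small. Since $v(y)\le b(x,y)\le C|x||y|$, we have
$$\bar x\cdot y\le C|y|(|x|+|y|).$$
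This forces $|y|\le C|y'|$. By \eqref{vlow}, $\kappa|y|^2\le b(x,y)$, and so $|y|\le C|x|$. Now take $x=t\bar x+\xi$ with $r\le t\le2r$ and $|\xi|\le\e r$, where $\e$ is small and $r\le\e$. These points lie in $X$, and their partners satisfy
$$\kappa|y|^2\le t\,\bar x\cdot y+\e r|y|+C|x||y|^2\le C\e r|y| .$$
Mass balance gives $\e^{n-1}r^n\le C\e^nr^n$, which is false for small $\e$. This proves the claim.

Consequently the sets $\{u\le h\}$ and $\{v\le h\}$ shrink to the origin as $h\to0$, and along $G$ we have $x\to0$ if and only if $y\to0$.

Next, use the second bound in \eqref{E} and $|x|^2\le Cx_n$ when $y_n\ge|y'|$, and the third bound and \eqref{vlow} when $y_n\le|y'|$. We obtain
\begin{equation}\label{err}
|E(x,y)|\le o(1)\bigl(x_ny_n+v(y)\bigr)\qquad\text{as }(x,y)\to(0,0).
\end{equation}
We work so close to the origin that the factor $o(1)$ is at most $1/10$. Since $u,v\ge0$, we then have
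\begin{equation}\label{pair}
u(x)+v(y)=b(x,y)\le2|x||y|\qquad\text{on }G.
\end{equation}
Moreover, for $z,x^1,\dots,x^m\in\overline X$ near the origin and $\lambda_i\ge0$ with $\sum\lambda_i\le1/2$,
\begin{equation}\label{quasi}
z'=\sum\lambda_i(x^i)',\quad z_n\le\tfrac34\sum\lambda_ix^i_n\qquad\Longrightarrow\qquad u(z)\le\sum\lambda_iu(x^i).
\end{equation}
Indeed, if $y$ is a partner of $z$, then by \eqref{err}
$$u(z)\le z'\cdot y'+\tfrac{11}{10}z_ny_n-\tfrac9{10}v(y)\le\sum\lambda_i\Bigl[(x^i)'\cdot y'+\tfrac9{10}x^i_ny_n-\tfrac{11}{10}v(y)\Bigr],$$
and each bracket is at most $b(x^i,y)-v(y)\le u(x^i)$.

\step{5}{Normalization of the sections}

\begin{lemma}\label{sec}
There are $\rho_0,C_0>0$ and, for all small $h$, a block diagonal matrix $A={\rm diag}(A',d)$ with $\det A=h^{n/2}$, such that $A\to0$ and $hA^{-T}\to0$ as $h\to0$, and the following holds after substituting $Ax$ for $x$ and $hA^{-T}y$ for $y$ and dividing $b,u,v$ by $h$.
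\begin{itemize}
\item[(i)] On each fixed ball, $X$ and $Y$ are the epigraphs of functions $P_h$ and $Q_h$, with $|D^2P_h|\le C$ and $|D^2Q_h|=o(1)$, and $|D_{xy}b-\Id|\le o(1)|x|$.
\item[(ii)] Suppose that $B_\rho(x)$ lies in the convex hull of points $x^i\in\overline X$ with $|x^i|+u(x^i)\le R$. Then, for $h$ small depending on $\rho$ and $R$, the partners of $x$ are bounded by $C(\rho,R)$. The same holds with the roles of $X$ and $Y$ exchanged.
\item[(iii)] If $(x,y)\in G$, and either $\min(|x|,|y|)\le\rho_0$ or $b(x,y)\le1$, then $|x|+|y|\le C_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S:=\{x\in\overline X:u(x)\le h\}$, let $d:=\max_Sx_n$, and let $K$ be the convex hull of the projection of $S$ on $\R^{n-1}$. By \eqref{alex} and $x_n\ge\kappa|x|^2$,
$$B'_{\kappa\sqrt h}\subset K\subset B'_{C\sqrt d}.$$
Also $d\to0$. Since the partners of $te_n$ tend to $0$, we have $u(te_n)=o(t)$, so $h/d\to0$. By John's lemma there is $A'$ such that the convex hull of $K\cup(-K)$ lies between $n^{-1/2}A'B_1'$ and $A'\overline{B_1'}$. Then
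\begin{equation}\label{A}
|A'|^2\le Cd,\qquad |(A')^{-1}|\le Ch^{-1/2}.
\end{equation}
We rescale with $A={\rm diag}(A',d)$, and adjust the determinant at the end. Clearly $A\to0$ and $hA^{-T}\to0$. We have
$$P_h(x')=\tfrac1dP(A'x'),\qquad Q_h(y')=\tfrac dhQ\bigl(h(A')^{-T}y'\bigr),$$
so $|D^2P_h|\le C$ and $|D^2Q_h|\le Cd$.

From now on we use the new coordinates. Thus $S=\{u\le1\}\subset\overline{B_1'}\times[0,1]$, there is $\bar x\in S$ with $\bar x_n=1$, and $K$ contains some ball of radius $\kappa$. Statements \eqref{err}--\eqref{quasi} are invariant under the rescaling. They apply to points of any fixed ball, of $S$, and of $\{v\le1\}$, and to the partners of such points, because all of these tend to the origin in the old coordinates as $h\to0$. Only points of this kind appear below.

\emph{Proof of (ii).} If $y$ is a partner of $x$, then $v(y)\le2R|y|$ by \eqref{pair}. So \eqref{supp} and \eqref{err} give
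$$R\ge u(x^i)-u(x)\ge(x^i-x)\cdot y-o(1)|y|,$$
and for some $i$ we have $(x^i-x)\cdot y\ge\rho|y|$. With the roles exchanged, one gets in the same way $R\ge v(y^i)-v(y)\ge(y^i-y)\cdot x-o(1)(1+|x|)$.

\emph{Growth of $u$.} Since $D^2P(0)>0$, near the origin $P(\lambda x')\le\frac34\lambda P(x')$ for $0\le\lambda\le1/2$. Given $x$, put $m:=\max\{2,u(x)\}$. Then $(x'/m,3x_n/(4m))$ lies in $\overline X$, and by \eqref{quasi} it lies in $S$. Hence
\begin{equation}\label{grow}
x'\in mK,\qquad x_n\le\tfrac43m,\qquad |x|\le C(1+u(x)).
\end{equation}

\emph{Volumes.} Let $\Lambda:=(\det A)^2/h^n$. For a small fixed $s$, the set $s(K+\bar x')\times[s/4,3s/4]$ lies in $\overline X$ because $P_h\le C|x'|^2$, and it lies in $S$ by \eqref{quasi}. So $S$ contains a ball of radius $\kappa$. By (ii), the concentric ball of half the radius is transported into $B_C$. Mass balance in the old coordinates gives $\det A\le Ch^n/\det A$, that is, $\Lambda\le C$.

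Let $\phi(y'):=\max_{\xi\in K}\xi\cdot y'$. If $(x,y)\in G$, then by \eqref{err} and \eqref{grow}
$$u(x)\le x'\cdot y'+\tfrac{11}{10}x_ny_n\le\max\{2,u(x)\}\bigl(\phi(y')+2y_n\bigr).$$
Hence $x\in S$ whenever $\phi(y')\le1/4$ and $y_n\le1/8$. Since $Q_h\to0$, mass balance gives, for each fixed $R$ and all small $h$,
$$\bigl|\{\phi\le1/4\}\cap B_R'\bigr|\le C\Lambda,$$
with $C$ independent of $R$. The convex set $\{\phi\le1/4\}$ contains $B'_{1/4}$, so $\Lambda\ge\kappa$. If it contained a point of norm $R$, the left-hand side would be at least $\kappa R$. As $\Lambda\le C$, this is impossible for a large fixed $R$. Thus $\phi(y')\ge|y'|/(4R)$, which means that $K\supset B'_\kappa$.

\emph{Growth of $v$.} Let $z\in\overline X$ be small. Put $s:=\frac43z_n$ and write $z'=s\bar x'+s'\xi$, with $\xi\in K$ and $0\le s'\le C|z|$. By \eqref{quasi}, $u(z)\le s+s'\le1$. So $\overline X\cap B_\kappa\subset S$. Given $y\ne0$, take $z=(ty'/|y|,t)$ with $t$ small and fixed. Then $z\in S$, and $z\cdot y\ge t|y|$ because $y_n\ge0$. By \eqref{err},
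$$1+v(y)\ge b(z,y)\ge\tfrac9{10}t|y|-\tfrac1{10}v(y),$$
so $|y|\le C(1+v(y))$.

Combining this with \eqref{grow} and \eqref{pair}, for the pairs considered in (iii) we get
$$|x|+|y|\le C\bigl(1+b(x,y)\bigr)\le C\bigl(1+2|x||y|\bigr).$$
This proves (iii) with $\rho_0=\min\{1,1/(4C)\}$.

Since $\kappa\le\Lambda\le C$, we may multiply $A$ by a factor bounded above and below to get $\det A=h^{n/2}$. This changes only the constants. Finally, \eqref{A} now gives $d\le C\sqrt h$, so $|A|^2\le Cd$ and $|A^{-1}|\le C/d$. By \eqref{cov} and \eqref{E}, on fixed balls
$$|D_{xy}b-\Id|\le o(1)|A|^2|A^{-1}|\,|x|=o(1)|x| ,$$
which completes the proof of (i).
\end{proof}

\step{6}{The blow-up}
In the coordinates of Step 4, define
$$Z(h):=h^{-1-n/2}\int\bigl(h-b(x,y)\bigr)_+d\gamma .$$
By Lemma \ref{sec}(iii), $Z$ is bounded near $0$. Choose $h_k\to0$ such that $Z(h_k)\to\limsup_{h\to0}Z(h)$. Rescale as in Lemma \ref{sec} with $h=h_k$, and divide $\gamma$ by $h_k^{n/2}$. The densities converge locally uniformly to $f(0)$ and $g(0)$, and $b\to x\cdot y$.

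Along a subsequence, $P_{h_k}$ converges in $C^2_{\rm loc}$ to a quadratic form $q\ge0$, the plans converge vaguely to a measure $\gamma_\infty$, and the sets $G$ converge locally in the Hausdorff sense to a closed set $G_\infty$. This set contains $(0,0)$ and the support of $\gamma_\infty$, and it is cyclically monotone. By Rockafellar's theorem, $G_\infty\subset\partial U$ for a lower semicontinuous convex function $U:\R^n\to[0,\infty]$ with $U(0)=0$. Let $V:=U^*$.

Let $\Omega$ and $\Omega^*$ be the interiors of the convex hulls of the two projections of $G_\infty$. By Lemma \ref{sec}(iii), they coincide in $B_{\rho_0}$ with $\{x_n>q(x')\}$ and $H$, and
\begin{equation}\label{lim}
|x|+|y|\le C_0\quad\text{if $(x,y)\in G_\infty$ and either $\min(|x|,|y|)<\rho_0$ or $x\cdot y<1$.}
\end{equation}
Each point of $\Omega$ is interior to the convex hull of finitely many points of the first projection. By \eqref{pair}, these are limits of points at which $u$ stays bounded. So, by Lemma \ref{sec}(ii), no mass escapes to infinity from a neighbourhood of that point. The same is true in $\Omega^*$. Hence the marginals of $\gamma_\infty$ are exactly $f(0)\mathbf 1_\Omega$ and $g(0)\mathbf 1_{\Omega^*}$.

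Using Lemma \ref{sec}(iii) once more, for $0<t\le1$ we have
\begin{equation}\label{max}
Z_\infty(t):=t^{-1-n/2}\int(t-x\cdot y)_+d\gamma_\infty=\lim_{k\to\infty}Z(th_k)\le Z_\infty(1).
\end{equation}

\step{7}{The monotonicity formula}
Fix $t\in(0,1)$. For a unit vector $e\in H$, the ray $\{se\}$ meets $\Omega$ in an interval $0<s<R$. If $R>C_0+1$, replace $R$ by $C_0+1$; by \eqref{lim} this does not affect the integrals below. The function $\psi(s):=s\frac{d^+}{ds}U(se)$ is nondecreasing, with $\psi(0^+)=0$. For a.e.\ $x=se$ we have $\psi=x\cdot\nabla U(x)$ and $s\psi'=\psi+x\cdot D^2U(x)x$. Integrating by parts,
\begin{equation}\label{ray}
\begin{split}
n\int_0^R(t-\psi)_+s^{n-1}ds&=R^n\bigl(t-\psi(R^-)\bigr)_++\int_{(0,R)}s^n\,d\min\{\psi,t\}\\
&\ge\int_{\{\psi<t\}}s^n\psi'(s)\,ds .
\end{split}
\end{equation}
Integrating over $e$, and arguing in the same way for $V$ on $\Omega^*$, we obtain
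\begin{align*}
n\int(t-x\cdot y)_+d\gamma_\infty&\ge\int_{\{x\cdot y<t\}}\bigl(x\cdot y+x\cdot D^2U(x)x\bigr)d\gamma_\infty,\\
n\int(t-x\cdot y)_+d\gamma_\infty&\ge\int_{\{x\cdot y<t\}}\bigl(x\cdot y+y\cdot D^2V(y)y\bigr)d\gamma_\infty .
\end{align*}
Both marginals are absolutely continuous. So, for $\gamma_\infty$-a.e.\ $(x,y)$, both Hessians exist, and $D^2V(y)$ is the inverse of $W:=D^2U(x)$. Adding the two inequalities gives
\begin{equation}\label{mono}
2n\int(t-x\cdot y)_+d\gamma_\infty\ge\int_{\{x\cdot y<t\}}\Bigl(4\,x\cdot y+\bigl|W^{1/2}x-W^{-1/2}y\bigr|^2\Bigr)d\gamma_\infty .
\end{equation}
On the other hand, $Z_\infty$ is locally Lipschitz on $(0,1]$, and for a.e.\ $t$
$$t^{2+n/2}Z_\infty'(t)=\int_{\{x\cdot y<t\}}x\cdot y\,d\gamma_\infty-\frac n2\int(t-x\cdot y)_+d\gamma_\infty .$$
By \eqref{mono}, $Z_\infty$ is nonincreasing. By \eqref{max}, it is therefore constant.

Fix $t$ with $Z_\infty'(t)=0$. Then $Wx=y$ a.e.\ on $\{x\cdot y<t\}$, and equality holds in \eqref{ray} for a.e.\ $e$. For a.e.\ $e$ this means that $\psi(R^-)\ge t$, that $\min\{\psi,t\}$ is absolutely continuous, and that $s\psi'=2\psi$ where $\psi<t$. Hence there is $s_e\le R$ such that $\psi(s)=t(s/s_e)^2$ on $(0,s_e)$. By \eqref{lim}, $s_e\le C_0$, and $\psi(s)\le C_0s$ for $s<\rho_0$. So $s_e\ge\rho_1:=\min\{\rho_0,t/C_0\}$.

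We conclude that $\Omega\supset H\cap B_{\rho_1}$, so that $q=0$. Moreover, in $H\cap B_{\rho_1}$ the function $U$ is homogeneous of degree two and satisfies $\kappa|x|^2\le U\le C|x|^2$.

\step{8}{Conclusion}
Let $\hat U$ be the homogeneous extension to $H$ of the restriction of $U$ to $H\cap B_{\rho_1}$. It is convex, and $|\nabla\hat U(x)|\ge\kappa|x|$. If $(x,y)\in G_\infty$, $x\in\Omega$, and $y$ is small, then $U(x)\le x\cdot y\le C_0|y|$, so $x\in B_{\rho_1}$. Therefore $(\nabla\hat U)_\sharp(f(0)\mathbf 1_H)=g(0)\mathbf 1_H$ near the origin, and everywhere by homogeneity.

In particular $\partial_n\hat U\ge0$. As in \cite{CF} we now reflect. The even extension of $\hat U$ is convex, and its gradient sends $f(0)\,dx$ to $g(0)\,dy$ on all of $\R^n$. Hence it is an entire Alexandrov solution of $\det D^2\hat U=f(0)/g(0)$. By the J\"orgens--Calabi--Pogorelov theorem, such solutions are quadratic polynomials \cite[Theorem 1.1]{CL}. Thus $\hat U=\frac12x\cdot Wx$ with $W$ constant, positive definite, and block diagonal.

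Substitute $W^{-1/2}x$ for $x$ and $W^{1/2}y$ for $y$, and normalize the measures. Then both densities tend to $1$, and $G_\infty$ contains $(z,z)$ for all $z\in\overline H\cap B_{2r}$, for some small $r>0$. By Lemma \ref{sec}(iii), monotonicity, and \eqref{diag},
$$\sup\bigl\{|x-y|:(x,y)\in G,\ \min(|x|,|y|)\le r\bigr\}\to0\qquad\text{as }k\to\infty .$$
Dilate $B_r$ to $B_1$. Since $q=0$, both boundaries converge to $\partial H$ in $C^2$. The $C^\alpha$ seminorms of the densities tend to zero, and $|D_{xy}b-\Id|\le o(1)|x|$. So the hypotheses of Lemma \ref{point} hold with $\e=o(1)$ and $\omega(s)=o(1)s^\alpha$. Applying that lemma for one large $k$, we find that $(0,0)$ is regular and that $T$ is $C^{1,\alpha}$ near the origin. All the changes of coordinates were of class $C^2$, so the same holds in the original variables.\qed

\section{Counterexamples}

\noindent\emph{Proof of Theorem \ref{t3}.}
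For (i) the classical radial solution suffices. Take $X=\{1<|x|<2^{1/n}\}$ and $Y=B_1$. The map
$$T(x)=(|x|^n-1)^{1/n}\frac x{|x|}$$
preserves volume and is the gradient of a convex function, so it is optimal. It is not Lipschitz near any point of $\{|x|=1\}$.

For (ii) and (iii) we use a holomorphic form of the partial Legendre transform, a tool also used in \cite{J}. Identify $H$ with $\{w=s+it:t>0\}$. Let $\Phi$ be holomorphic in $H$ and continuous in $\overline H$, with $\Phi(w)-w$ bounded. Write $\Phi'=a+ia^*$ and assume $a>0$ in $H$. Set
$$x(w):=(s,\operatorname{Im}\Phi(w)),\qquad y(w):=(\operatorname{Re}\Phi(w),t),\qquad P(s):=\operatorname{Im}\Phi(s).$$
Since $\partial_t\operatorname{Im}\Phi=\partial_s\operatorname{Re}\Phi=a>0$, the maps $x$ and $y$ are diffeomorphisms of $H$ onto $\{x_2>P(x_1)\}$ and onto $H$. By the Cauchy--Riemann equations,
$$D(x\circ y^{-1})=\frac1a\begin{pmatrix}1&a^*\\a^*&a^2+(a^*)^2\end{pmatrix}.$$
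This matrix is symmetric and positive definite, with determinant $1$. So $x\circ y^{-1}$ is the volume preserving gradient of a convex function on $H$. For any bounded open set $Y\subset H$ and $X:=x(y^{-1}(Y))$, the optimal map from $X$ to $Y$ is therefore $T=y\circ x^{-1}$, and
\begin{equation}\label{DT}
|DT|\ge\max\{a,1/a\}.
\end{equation}

\step{1}{Proof of (ii)}
Let $F\subset(-1,1)$ be compact, nowhere dense, and of positive measure. Take a smooth $a_0\ge0$ on $\R$ with zero set $F$, such that $a_0-1$ has compact support and integral zero. Define $\Phi$ by
$$\Phi'(w)=1+\frac1{\pi i}\int_\R\frac{a_0(\tau)-1}{\tau-w}\,d\tau .$$
Then $\Phi$ is smooth in $\overline H$, $\Phi'-1=O(|w|^{-2})$, and $a>0$ is the Poisson extension of $a_0$. As $F$ has empty interior, $\operatorname{Re}\Phi$ is strictly increasing on $\R$. Hence $x$ and $y$ extend to homeomorphisms of the closures, and they are local diffeomorphisms away from $F$.

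Let $Y\subset H$ be a smooth bounded convex domain whose boundary contains an open segment of $\partial H$ around $y(F)$. Near $x(F)$ the domain $X$ is the epigraph of the smooth function $P$. Elsewhere $\partial X$ is the image of $\partial Y$ under a local diffeomorphism. So $X$ is smooth and simply connected, and $T$ is a homeomorphism of the closures. By \eqref{DT}, $DT$ is unbounded near each point of $x(F)$, a set of positive length.

\step{2}{Proof of (iii)}
Let $p$ be the odd function with $p=\omega$ on $[0,1]$, $p(\tau)=\omega(1)(2-\tau)$ on $[1,2]$, and $p=0$ on $[2,\infty)$. For small $\delta>0$ set
$$\Phi(w):=w-\frac\delta\pi\int_\R p(\tau)\log\Bigl(1-\frac w\tau\Bigr)d\tau .$$
Then $P(0)=0$ and $P'=\delta p$. Since $\int p=0$, we have $|\Phi(w)-w|\le C\delta$. Moreover
$$a(w)=1+\frac{2\delta}\pi\int_0^\infty p(\tau)\operatorname{Re}\frac\tau{\tau^2-w^2}\,d\tau .$$
Let $\rho=|w|$. The integrand is nonnegative for $\tau\ge2\rho$. For $0<\tau<2\rho$, concavity of $\omega$ gives $|p(\tau)-p(\rho)|\le C|\tau-\rho|/\rho$, while $|\tau^2-w^2|\ge\tau|\tau-\rho|$. So the integral over $(0,2\rho)$ differs by at most $C$ from
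$$\frac{p(\rho)}2\log\frac{|4\rho^2-w^2|}{\rho^2}\ge0 .$$
Hence $a\ge1-C\delta>0$, and the construction applies.

Take $Y=H\cap B_3$. We have $|T(x)-x|\le C\delta$, $Q=0$, and $P'$ has modulus $2\delta\omega$ in $(-1,1)$. Thus \eqref{h1}--\eqref{h4} hold with modulus $\e\omega$ if $\delta$ is small. However, since $[\omega]=\infty$,
$$a(it)=1+\frac{2\delta}\pi\int_0^\infty\frac{\tau\,p(\tau)}{\tau^2+t^2}\,d\tau\to\infty\qquad\text{as }t\to0 .$$
By \eqref{DT}, $T$ is not Lipschitz near the origin.\qed

\end{document}
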